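# Random quadrangulations with bounded degrees converge to the Brownian sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every sufficiently large $\Delta$, a uniform quadrangulation of the sphere with $n$ faces and all vertex degrees at most $\Delta$ converges in law to the Brownian sphere when distances are rescaled by a constant times $n^{-1/4}$. More generally, we allow any local weight which is close to 1 at vertices of moderate degree and arbitrary in $[0,1]$ at the others. This includes the curvature-squared action at weak coupling. The proof rests on an exact representation of the constrained map: it is obtained from a freely glued Boltzmann map by replacing its large vertices with patches of bounded degree.

## 1 Introduction

### 1.1 Overview

Random planar maps were proposed in the 1980s as a discretization of two-dimensional quantum gravity. The proposal relies on *universality*: the large-scale geometry of the map should not depend on the local rules by which it is built. Le Gall [LG13] and Miermont [Mie13] identified this geometry for uniform quadrangulations, by proving convergence to the *Brownian sphere*. The same limit is now known for maps with prescribed face degrees, simple maps, and several other families; see [AA17, AA21, Mar22] and the recent work [Stu26].

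These results start from an exact bijection, or from a decomposition relating the model to one which has a bijection. The same is true of the results on random walk. Gwynne and Hutchcroft [GH20] and Gwynne and Miller [GM21] found the displacement exponent for maps encoded by walks with independent steps, and [GH20] points out how closely the method is tied to this encoding. The recent scaling limits for random walk on tree-weighted and FK–Ising maps [Hol26, OAI26] also concern exactly encoded models.

The most basic local rule outside this framework is a bound on the curvature. The known bijections control the degrees of the faces or, dually, those of the vertices, but not both. Maps with weights on both were studied by character expansions in [DI93, KSW96], where pure gravity behavior was found for special weights. To our knowledge, no Brownian scaling limit has been proved for a natural family in which vertex and face degrees are both bounded. We prove one here.

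**Theorem 1.1.** *There is $D<\infty$ such that the following holds for each $\Delta\ge D$. Let $Q_n$ be uniform among rooted quadrangulations of the sphere with $n$ faces and maximum degree at most $\Delta$. There is $c=c(\Delta)>0$ such that $(\mathcal V(Q_n),\,c\,n^{-1/4}\operatorname{dist}^{Q_n})$ converges in law to the Brownian sphere in the Gromov–Hausdorff topology.*

Multiple edges are allowed throughout. By [ST07], random walk on a bounded-degree planar graph has relaxation time at least a constant times the number of vertices. Theorem 1.1 therefore shows that the relaxation time on $Q_n$ is at least of order $\operatorname{diam}(Q_n)^4$, a spectral form of the subdiffusivity in [GH20]. We do not determine the displacement exponent on $Q_n$, and we do not treat small $\Delta$.

### 1.2 Main result in the general case

Give the vertices of a quadrangulation $Q$ i.i.d. spins $\sigma$ with values in any probability space. A *local weight of range $\rho$* is a measurable function $w(Q,\sigma,v)\in[0,1]$ which depends only on the star (see Section 1.3) of the ball of radius $\rho$ around $v$, marked at $v$, and on the spins in this ball. Put $w(Q)=\mathbb E\prod_v w(Q,\sigma,v)$.

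**Theorem 1.2.** *For each $\rho\ge0$ there are $\epsilon>0$ and $D<\infty$ with the following property. Let $w$ be a local weight of range $\rho$ such that*
$$w(Q,\sigma,v)\ge1-\epsilon\quad\text{whenever }\deg v\le D. \tag{1.1}$$
*Sample a rooted quadrangulation $Q_n$ with $n$ faces with probability proportional to $w(Q_n)$. Then the conclusion of Theorem 1.1 holds for some $c=c(w)>0$.*

Theorem 1.1 is the case $w=\mathbf 1_{\deg v\le\Delta}$. Another example is $w=e^{-\beta(\deg v-4)^2}$ with $\beta>0$ small, the lattice curvature-squared action. Either weight may also be coupled to a bounded finite-range spin system at high temperature.

### 1.3 Basic notation

**Complexes.** A *complex* is a collection of oriented polygons with some sides glued in pairs. Each side is directed with its face on the left, and a *root* is a distinguished side. A vertex is *interior* if it is completely surrounded by faces. An *embedding* of complexes is injective on faces and preserves gluings; it may glue further sides. We write $|K|$ for the number of faces. Unrooted objects are counted with weight $1/|\mathrm{Aut}|$.

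**Sets of vertices.** A *step* moves between two vertices of a common face. A set $T$ of vertices is *linked* if it is connected by steps, and $T^{+j}$ is the set of vertices within $j$ steps of $T$. The *star* of $T$ consists of the faces incident to $T$, glued only along the edges incident to $T$.

**Asymptotics.** Constants $c,C>0$ may change from line to line. We abbreviate "with probability tending to 1" to *w.h.p.* We write $o_n^\infty(n)$ for a quantity which decays faster than every power of $n$.

### 1.4 Perspective and approach

One would like to expand $\prod_v(1+(w-1))$ and group the terms into clusters. The clusters are glued to each other freely, so they behave like the faces of a Boltzmann map. But their weights have signs, so the expansion gives no coupling and no control of distances. For a hard constraint this cannot be cured by rescaling $w$, since free gluing with positive weights creates vertices of arbitrarily large degree.

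We allow the large vertices to form, and then *blow up* each of them into a patch of bounded degree. This has to be done so that the result has exactly the desired law. A vertex of degree $k$ can be blown up in exponentially many ways, so each way needs only an exponentially small weight. We can therefore undo blow-ups by scattering very sparse independent flags on the target map. Every discrepancy then becomes a rare defect of *positive* weight. This is the main new idea.

The freely glued map has one giant Boltzmann component, which converges by [Mar22]. We compare its metric with that of the blown-up map by a subadditive argument.

Several ingredients are borrowed. Expansions with positive weights go back to the random-cluster representation [ES88]. Our cell models are the stuffed maps of Borot [Bor14] (see also [Pag25]), and we decompose them into gaskets as in [BBG12]. The giant component is analogous to the cores in [BFSS01]. The comparison of metrics follows the strategy of Curien and Le Gall [CL19] and Lehéricy [Leh19]. Their exact skeleton decompositions are not available for our face weights, so we construct a stationary substitute.

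### 1.5 Outline

Section 2 states the facts we need about Boltzmann maps and cell models. Section 3 proves Theorem 1.2. Section 4 proves the estimates stated in Section 2.

## 2 Preliminaries

### 2.1 Boltzmann maps

We refer to [BDG04, Cur23] for the following facts. Given weights $q=(q_k)_{k\ge1}$, a bipartite map has weight $q(M)=\prod_fq_{\deg(f)/2}$. Let
$$\phi_q(x)=x-\sum_k\binom{2k-1}{k}q_kx^k,$$
and let $R$ be the power series solution of $\phi_q(R)=1$. The total weight of maps filling a polygon with $2\ell$ sides is
$$W_\ell=\binom{2\ell}{\ell}\int_0^Rx^\ell\phi_q'(x)\,dx. \tag{2.1}$$

Nonnegative weights are *regular critical* if $R<\infty$, $\phi_q'(R)=0$, and $q_k(4R)^k$ decays exponentially. We always assume $q_2>0$. In this case (2.1) gives $W_{\ell+1}\le4RW_\ell$. Uniform quadrangulations correspond to $q=\delta_2/12$ and $R=2$, and we write $W^0_\ell\asymp8^\ell\ell^{-5/2}$ for the resulting values.

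**Theorem 2.1** ([Mar22, Theorem 2]). *Let $M_n$ be uniform among rooted bipartite maps with $f_n(k)$ faces of degree $2k$ for each $k$, and let $\sigma_n^2=\sum_kk(k-1)f_n(k)$. Suppose that the largest face degree is $o(\sigma_n)$. Then $M_n$, with distances multiplied by $(3/(2\sigma_n))^{1/2}$ and with the uniform measure on vertices, converges to the Brownian sphere in the Gromov–Hausdorff–Prokhorov topology.*

The Brownian sphere is homeomorphic to the two-sphere [LP08], and its measure has full support.

Suppose that the faces carry independent random weights $s(f)\ge\deg(f)/4$, whose law $\mathbb P_k$ depends only on $k=\deg(f)/2$. Let $\operatorname{vol}(T)$ be the total weight of the faces incident to $T$.

**Lemma 2.2.** *Let $q$ be regular critical, with $\sum_kq_k(4R)^k\mathbb E_k[e^{\theta_0s}]<\infty$ for some $\theta_0>0$. For each $j\ge0$ there are $\theta,C>0$ such that, for all $t\ge1$,*
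$$\sum_{M\text{ rooted}}q(M)\,\mathbb E\sum_Te^{\theta\operatorname{vol}(T^{+j})}\le C^t .$$
*The inner sum is over linked sets of $t$ vertices which meet the root face.*

### 2.2 Slices

We use the slice decomposition of [BG12], which is equivalent to the labeled tree coding in [Mar22, Section 2.1]. Let $q$ be regular critical.

A *node* of height $h$ is a down-step from $h$ to $h-1$. When a node is *expanded*, it is declared a leaf with probability $1/R$. Otherwise it is replaced by a path with $k\ge1$ down-steps and $k-1$ up-steps, each such path having probability $q_kR^{k-1}$. The old step and the new path bound a face of degree $2k$, and the new down-steps are the children of the node.

Expanding a node and all its descendants produces a critical Galton–Watson tree, called a *slice*. We *zip* the final path by gluing each up-step to the first later down-step which returns to its starting height, if there is one.

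To *close* a slice started at height 0, regard its initial step, traversed backward, as a last up-step, and zip cyclically. This gives a map $M$ with a marked edge and a marked vertex $v_*$, the lowest one. Each such triple has probability $q(M)/R$. Heights equal distances to $v_*$ up to a constant. We write $\mathbb v$ for the upper endpoint of the marked edge.

For a slice started at height $t\ge1$, an *exit* is a node of height at most 0 whose strict ancestors have positive height. Let $Y$ be the number of exits and $p(t)=\mathbb P[Y\ge1]$. Put $p(t)=1$ for $t\le0$.

**Lemma 2.3.** *The following hold uniformly in $t,m,j\ge1$.*

(a) *$p(t)\asymp t^{-2}$.*

(b) *$\mathbb EY=1$, and the expected number of exits of height at most $-m$ is at most $Ce^{-cm}$.*

(c) *One can write $Y=Y'+Y''$, by splitting the exits into two classes, with $\mathbb E[Y'^2]\le Cm$ and $\mathbb EY''\le Ct/\sqrt m$.*

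(d) *In a sequence of independent slices started at height $t$, let $-\alpha_1,-\alpha_2,\dots$ be the heights of the exits, read either from left to right or from right to left. Then $\mathbb E\sum_{i\le j}e^{c\alpha_i}\le Cj$.*

### 2.3 Cell models

A *cell* is a finite complex of squares, possibly carrying labels, which is a sphere with holes of even perimeters $2\ell_i$. A *cell model* gives each cell $\mathfrak c$ a weight $a(\mathfrak c)$. The *trivial* cell, an unglued and unlabeled square, has weight 1. A *configuration* is a gluing of cells into a quadrangulation $H$ of the sphere. It has weight $z^{|H|}\prod a(\mathfrak c)$. Define
$$\|a\|_\kappa=\sum_{\mathfrak c\text{ rooted}}|a(\mathfrak c)|\,12^{-|\mathfrak c|}e^{\kappa|\mathfrak c|}\prod_iW^0_{\ell_i}=\sum_{H\text{ rooted}}12^{-|H|}\sum_{\mathfrak c}|a(\mathfrak c)|e^{\kappa|\mathfrak c|}. \tag{2.2}$$
Only nontrivial cells are counted. The last sum is over labeled cells embedded in $H$ which contain the root face.

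The edges along which boundary sides of cells are glued form a graph, whose components we call *gaskets*. Each face of a gasket is bounded by one boundary component of a cell. We call such an incidence a *neck*. The necks join the gaskets and cells into a tree, and each neck splits $H$ into two *parts*. The part lying in a face of a gasket is the *decoration* of that face.

Let $q_k$ be the total weight of rooted decorations of perimeter $2k$. The fillings of a hole then have total weight (2.1), so
$$q=z\delta_2+\Theta(z,W). \tag{2.3}$$
Here $\Theta_k$ is the sum, over nontrivial cells rooted on a boundary of length $2k$, of $a(\mathfrak c)z^{|\mathfrak c|}$ times the product of $W_{\ell_i}$ over the other holes.

**Proposition 2.4.** *For each $\kappa>0$ the following holds for all small enough $\eta_0>0$. Let $a,a'$ be complex cell weights. They may depend analytically on $z$, for $|z|<1/11$, and on a further parameter. Suppose that $\|\sup|a|\|_\kappa$ and $\|\sup|a'|\|_\kappa$ are at most $\eta_0$. Let $Z(z)$ be the total weight of rooted configurations, with $a'$ used for the root cell. Then*
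$$[z^n]Z\sim Az_c^{-n}n^{-5/2}$$
*uniformly, with $|A|\asymp1$. The number $z_c$ depends only on $a$, is analytic in the parameter, and satisfies $|z_c-1/12|<1/200$.*

*If $a\ge0$ does not depend on $z$, then $z_c>0$ and $q=q(z_c)$ is regular critical. Moreover, Lemma 2.2 applies with $s(f)$ the size of the cell bordering $f$.*

In the nonnegative case, let $\nu$ be the finite measure on rooted configurations at $z=z_c$, and let $\mathbb P_n=\nu[\,\cdot\mid|H|=n]$. Let $\mathbf P$ be the law of a slice with weights $q(z_c)$ and independent decorations in its faces. Closing it gives a configuration $H$ with a distinguished gasket $M$. Put $\mathbf P_n=\mathbf P[\,\cdot\mid|H|=n]$.

**Proposition 2.5.** *In this setting the following hold.*

(i) *The laws of the unrooted configuration under $\mathbb P_n$ and $\mathbf P_n$ differ by $o(1)$ in total variation. Under $\mathbf P_n$, w.h.p. the smaller part of each neck and each decoration of $M$ have at most $n^{0.7}$ squares.*

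(ii) *Under $\mathbf P_n$, the map $M$ rescaled by a constant times $n^{-1/4}$ converges as in Theorem 2.1.*

(iii) *If the event $A$ is determined by an exploration of the slice up to a stopping time, then*
$$\mathbf P_n[A,\text{ at least }\delta n\text{ squares are unexplored}]\le C\delta^{-1}\sqrt n\,\mathbf P[A].$$

(iv) *Outside a set of $\nu$-measure $o^\infty_n(n)$, the following holds whenever $|H|\le n$. Each cell has at most $\log^2n$ squares, and each part of a neck with at most $n^{0.8}$ squares has diameter at most $n^{0.22}$.*

## 3 The core argument

### 3.1 Blowing up vertices

Fix large integers $b\ge4$ and $D_0\ge5b$, to be chosen later, and set $D=4D_0$. A vertex is *big* if its degree exceeds $D_0$.

For even $m$, take a binary tree with $m/2$ vertices and logarithmic height. Take one square for each vertex and one for each edge. Glue two opposite sides of each edge square to free sides of the squares of its endpoints. The result $\Gamma_m$ is a $2m$-gon made of $m-1$ squares. It has no interior vertex, at most three corners at each vertex, and diameter $O(\log m)$.

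Call the vertices of $\Gamma_m$ alternately *poles* and *tips*. A boundary side is *inward* if it runs from a tip to a pole, and *outward* otherwise. Root $\Gamma_m$ at an inward side.

Let $u$ be a big vertex of degree $k$, and put $m=m(k)=2\lfloor k/(2b)\rfloor$. A *cut* at $u$ is a sequence $y_1,\dots,y_m$ of distinct sides starting at $u$, in counterclockwise order, which divides the corners at $u$ into arcs of at most $4b$ corners. Let $N_k$ be the number of cuts. Fixing $y_1$ and choosing $y_{i+1}$ in the $i$th run of $b$ sides after it shows that
$$N_k\ge b^{m-1}. \tag{3.1}$$

To *blow up* $u$, slit these $m$ edges open from $u$ and insert $\Gamma_m$. That is, glue $y_i$ to the $i$th inward side, and glue its former partner to the outward side at the same tip. The result is a quadrangulation in which $u$ has been replaced by the $m$ poles.

Blow-ups at different vertices commute. Indeed, if both sides of an edge are used, then in either order each is glued to an inward side and the two outward sides are glued together.

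Let $G$ be obtained from $H$ by blowing up some big vertices. Call the other big vertices *spared*. Let $\pi:\mathcal V(G)\to\mathcal V(H)$ send poles to the vertex they replace; we say that $v$ is *above* $\pi(v)$. The following are immediate from the construction.

- The map $\pi$ sends edges to edges, and each edge of $H$ has an edge above it.
- The set $\pi^{-1}(u)$ has diameter at most $C\log\deg u$ and total degree at most $7\deg u$.
- If $u$ is not spared, the vertices above it have degree at most $\max(4D_0,16b+6)=D$.

A *flag* on a quadrangulation $G$ is a pair $(x,k)$, where $x$ is a side and $k>D_0$. Since $\Gamma_{m(k)}$ is a tree of squares, there is a unique gluing-preserving map $\Gamma_{m(k)}\to G$ sending the root to $x$. It need not be injective. Its image is the *patch* of the flag. Blowing up vertices produces one flag for each inserted patch. We call a set of flags *removable* if it arises in this way.

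**Lemma 3.1.** *A set of flags is removable if and only if the following hold.*

1. *Its patches are embedded and have disjoint sets of faces.*
2. *All their poles are distinct vertices of $G$.*
3. *Each inward side is glued to a face outside the patches.*
4. *For each flag $(x,k)$, each pole has at most $4b$ corners outside the patches, and these numbers sum to $k$.*

*In this case $H$ and the cuts are uniquely determined.*

*Proof.* The conditions are clearly necessary. Conversely, collapse the squares of the patches one at a time, identifying the two poles of a square and zipping its sides. By 1 and 2, the diagonals joining poles form a forest. So the two poles are distinct at each collapse, and we end with a quadrangulation $H$ of the sphere.

The poles of each patch merge into one vertex, and different patches give different vertices. By 3 and 4, this vertex has degree $k$ and the partners of the inward sides form a cut. By 3, each outward side is glued to a face of $H$ or to another outward side. Hence blowing up along these cuts reproduces $G$. $\square$

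Group a set of flags into *clusters* by joining two flags when their patches share a vertex. The four conditions do not couple different clusters. So *a union of clusters is removable if and only if each of them is.*

### 3.2 An exact representation

We will need one particular cell. Take a square $(v,u,v,u')$, and glue squares $(v,u,x,u)$ and $(v,u',x',u')$ to it along the two edges $vu$ and the two edges $vu'$. This is the star of a vertex $v$ of degree 4. It has two holes of perimeter 2, and we call it the *collar*.

**Proposition 3.2.** *Given $\rho$, one can choose $\kappa,b,D_0,\epsilon$ so that the following holds for each $w$ satisfying (1.1). There is a cell model $a\ge0$ with $\|a\|_\kappa\le\eta_0$, in which some big interior vertices of the cells are labeled as spared and some others carry cuts. Sample $H$ from $\nu$, choose independent uniform cuts at all remaining big vertices, and let $G$ be the result of blowing up along all cuts. Then:*

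(a) *Under $\nu/(4|H|)$, the unrooted map $G$ has weight $C\mu^{|G|}w(G)/|\mathrm{Aut}\,G|$ for constants $C,\mu>0$.*

(b) *A labeled copy of the collar has positive weight.*

(c) *For complex $|y|<2$, the total weight with an extra factor $y^{|G|-|H|}$ is that of a cell model $a_y$. This model is analytic in $y$, and $\|\sup_y|a_y|\|_\kappa\le\eta_0$.*

*Proof.* *Step 1: flags.* Fix a parameter $\zeta\in[1/13,1/11]$. Give a flag $(x,k)$ the weight
$$\lambda_k=\zeta^{1-m(k)}/N_k,\qquad\text{so that}\qquad|\lambda_k|\le(14/b)^{m(k)-1} \tag{3.2}$$
by (3.1), also for complex $\zeta$ near this interval. Put $\widetilde w=(1-\epsilon)^{-2}w$ at each vertex. Give a quadrangulation $G$ with a finite set $\mathcal A$ of flags the weight $\zeta^{|G|}\widetilde w(G)\prod_{\mathcal A}\lambda_k$. Summing over $\mathcal A$ contributes the factor $\prod_k(1+\lambda_k)^{4|G|}$. Since $G$ has $|G|+2$ vertices, its marginal has the form required in (a).

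Now undo all removable clusters of $\mathcal A$. By Lemma 3.1, this is a bijection, preserving automorphism groups, onto the following data: a quadrangulation $H$, a set $S$ of big vertices with cuts, and a set $\mathcal L$ of flags on the blown-up map such that

$(*)$ no patch of $\mathcal L$ shares a vertex with an inserted patch, and no cluster of $\mathcal L$ is removable.

Since $|G|=|H|+\sum_{u\in S}(m(\deg u)-1)$, the weight becomes
$$\zeta^{|H|}\prod_{u\in S}N_{\deg u}^{-1}\ \prod_{\mathcal L}\lambda_k\ \ \mathbb E\prod_{u\in\mathcal V(H)}Y_u,\qquad Y_u=\prod_{v\in\pi^{-1}(u)}\widetilde w(G,\sigma,v). \tag{3.3}$$
The cuts at a vertex of $S$ thus have total weight exactly 1.

*Step 2: marks and cells.* If $u$ is not spared, (1.1) gives $1+\epsilon\le Y_u\le(1-\epsilon)^{-2\deg u}$. For such $u$, expand $Y_u=1+\epsilon+(Y_u-1-\epsilon)$. Each resulting term of (3.3) is described by *marks* of four kinds, all of nonnegative weight:

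- a spared vertex $u$, of weight $Y_u\le2$;
- a *dummy* mark at an unspared vertex $u$, of weight $\epsilon$;
- a *soft* mark at an unspared vertex $u$, of weight $Y_u-1-\epsilon$;
- a flag of $\mathcal L$, of weight $\lambda_k$.

A mark of the first three kinds has *size* 1 and *core* $\{u\}$. A flag has size $2m(k)$, and its core is the image under $\pi$ of the vertices of its patch. The *support* of a dummy mark is its core. For any other mark with core $T$, the support is $T^{+(\rho+3)}$.

Glue the squares of $H$ only along the edges incident to supports. The components are the cells. Label each cell with its marks and with the cuts at the vertices of their supports.

The star of a support, with these labels, determines the support itself, the weight of the mark as a function of the spins, and the part of $G$ needed to test $(*)$. This remains true however the cell is glued to other cells. Flags in one cluster lie in one cell, and different cells use disjoint sets of spins.

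So (3.3) factorizes. We take $a(\mathfrak c)$ to be the expected product of the weights of the marks in $\mathfrak c$, times $N_{\deg u}^{-1}$ for each recorded cut, times the indicator of $(*)$. Big vertices outside the supports belong to $S$, and their cuts are independent and uniform. The collar with a dummy mark at $v$ has weight $\epsilon$, which gives (b).

For (c), write $y^{m(\deg u)-1}=1+(y^{m(\deg u)-1}-1)$ at each $u\in S$. Treat the second term as a *counting* mark, with size 1 and support $\{u\}$. Its weight has modulus at most $2^{\deg(u)/b}$.

*Step 3: the norm.* Let $\theta,C$ be given by Lemma 2.2 for uniform quadrangulations, with $s=1$ and $j=\rho+3$. Put $\kappa=\theta/5$, take $\eta_0$ from Proposition 2.4, and let $\eta>0$ be small.

Consider a cell in the last sum of (2.2) whose marks have total size $J$. There is a linked set $T$ with $|T|\le(2\rho+8)J$ which contains all the cores and meets the root face. The cell has at most $\operatorname{vol}(T^{+(\rho+3)})$ squares.

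Fix $H$ and $T$. The sum over cuts is an average, so we may also fix a cut at every big vertex. Assign each flag to the vertex below the origin of its side, and multiply the weight of each mark by $\eta^{-\text{size}}$. Sum first over flags and then over the other marks. The choices at $u\in T$, with $k=\deg u$, contribute at most
$$\Big(1+\frac{2\cdot\mathbf 1_{k>D_0}+(1-\epsilon)^{-2k}-1}{\eta}\Big)\Big(1+\frac{2^{k/b}\,\mathbf 1_{k>D_0}}{\eta}\Big)\exp\Big(7k\sum_{i>D_0}|\lambda_i|\eta^{-2m(i)}\Big).$$
Choose $b\ge\max(28\eta^{-2},6/\kappa)$, then $D_0$ large, then $\epsilon$ small. By (3.2), this expression is then at most $4e^{\kappa k}$ for every $k$. Since $\sum_{u\in T}\deg u\le4\operatorname{vol}(T)$, Lemma 2.2 gives
$$\big\|\sup|a_y|\big\|_\kappa\le\sum_{J\ge1}\eta^J\sum_{t\le(2\rho+8)J}(4C)^t .$$
This is at most $\eta_0$ if $\eta$ was chosen small enough.

*Step 4: criticality.* The weights $a=a_1$ depend analytically on $\zeta$. By Proposition 2.4, $\zeta\mapsto z_c$ maps $[1/13,1/11]$ continuously into itself. Choose $\zeta$ to be a fixed point. Then (3.3) is the unrooted form of $\nu$. $\square$

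### 3.3 Comparing distances in the gasket and in the blown-up map

From now on we use this cell model, and we write $r=n^{1/4}$. For each $u\in\mathcal V(M)$ choose a vertex $\hat u$ of $G$ above it.

**Proposition 3.3.** *There is $c\in(0,\infty)$ such that, in $\mathbf P_n$-probability,*
$$r^{-1}\max_{u,v\in\mathcal V(M)}\big|\operatorname{dist}^G(\hat u,\hat v)-c\operatorname{dist}^M(u,v)\big|\to0 .$$

We first replace $\operatorname{dist}^G$ by a metric which makes sense on pieces of $M$. Include in each decoration i.i.d. uniform variables on the sides of its squares. Generate each unrecorded cut as a fixed function of the cyclic sequence of variables around its vertex.

Let $K$ be a complex of decorated polygons, possibly with extra edges which border no face. Substitute the decorations, and call a vertex $u$ of the result *settled* if $\{u\}^{+2}$ consists of interior vertices. The subgraph of $G$ induced above the settled vertices is determined by $K$.

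Fix $L\ge1$. Let $\mathcal G(K)$ be this subgraph, with edges of length 1, together with one extra vertex, a *hub*, for each vertex of $K$. Use edges of length $L$ to join hubs which are adjacent in $K$, and to join each settled hub to the vertices above it. Let $d_K$ be the resulting metric on $\mathcal V(K)$. Then
$$d_K\le L\operatorname{dist}^K,\qquad d_{K'}\le d_K\ \text{ if $K$ embeds in $K'$}. \tag{3.4}$$
Moreover, each path in $\mathcal G(K)$ is already present for a finite subcomplex. We set $d_K(u,v)=\infty$ if $u$ or $v$ is not in $K$.

By Lemma 2.2 and Markov's inequality, $\mathbf P_n$-w.h.p. every linked set $T$ in $M$ has $\operatorname{vol}(T)\le C|T|+\log^2n$. Indeed, conditioning and rerooting cost only powers of $n$. Together with Proposition 2.5, this shows that w.h.p. the following hold, with $C$ independent of $L$.

**(P1)** The vertices of $M$ below a path of length $\ell$ in $\mathcal G(M)$ form a set whose $M$-diameter and total $H$-degree are at most $C(\ell+\log^2n)$.

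**(P2)** Each vertex of $\mathcal G(M)$ lying over a face $f$ is joined to a hub of $f$ by a path of length $o(r)$ which stays within $M$-distance $\log^3n$ of $f$. Each edge over $f$ belongs to $\mathcal G(K)$ whenever $K$ contains the star of the $\log^3n$-neighborhood of $f$.

**Lemma 3.4.** *For each $L$ there is $c_L\in(0,\infty)$ such that $r^{-1}\max|d_M-c_L\operatorname{dist}^M|\to0$ in $\mathbf P_n$-probability.*

*Proof of Proposition 3.3, assuming Lemma 3.4.* Clearly $d_M(u,v)\le\operatorname{dist}^G(\hat u,\hat v)+2L$.

Conversely, turn a geodesic of $\mathcal G(M)$ into a path of $G$ by lifting the edges between hubs and crossing $\pi^{-1}(x)$ at each hub $x$ it visits. An intermediate hub accounts for length at least $L$ in the old path. In the new path it accounts for at most $1+C\log\deg x\le L+\delta_L\deg x$, where $\delta_L\to0$ as $L\to\infty$. By (P1),
$$\operatorname{dist}^G(\hat u,\hat v)\le(1+C\delta_L)\,d_M(u,v)+O(\log^2n).$$
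Hence $c_{L'}\le(1+C\delta_L)c_L$ for all $L,L'$. So $c_L$ has a limit $c\in(0,\infty)$, and the proposition follows. $\square$

We need some terminology for the proof of Lemma 3.4. A *forest* is a sequence of decorated slices whose initial nodes have heights $-\alpha_i\le0$, with $\alpha_{i+1}\le\alpha_i+1$. We call $\alpha_i$ the *offset*. Joining consecutive initial nodes by up-steps gives a path, the *base*. Expanding and zipping gives a complex, in which we include the edges of the base.

To *explore down to level $k$*, expand nodes of height greater than $-k$ until none is left, and zip the excursions above $-k$. The unexpanded nodes with their descendants form, after a shift of heights, the *level-$k$ forest*. It embeds in the original complex. Given the exploration, its slices are independent with law $\mathbf P$.

The portion of this forest descending from one original slice is called a *block*, if it is nonempty. We then say that the slice *reaches* level $k$. If the slice started above level $k$, the base of its block begins and ends exactly at that level.

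The *geodesic* from a point of the base follows the first subsequent visits of the final path to lower and lower heights. It enters the level-$k$ forest at the start of a block. Two geodesics coincide below the minimum of the final path between their starting points.

*Proof of Lemma 3.4.* In this proof $\epsilon$ denotes an arbitrary small number.

*Step 1: a stationary forest.* Consider forests indexed by $\mathbb Z$ with $\alpha_1=0$, with the origin at the start of slice 1. Let $\tau$ send a forest to its level-1 forest, giving index 1 to the first slice which descends from a positive index.

Under $\tau$ the offsets evolve as a Markov chain. Each positive entry decreases by 1, and each zero is replaced by an independent finite word which is nonempty with positive probability. This chain is Feller for the product topology. Started from $\alpha\equiv0$, it satisfies
$$\mathbb E\sum_{|i|\le j}e^{c\alpha_i}\le Cj \tag{3.5}$$
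at all times, by Lemma 2.3(d). A limit of Cesàro averages is therefore an invariant law satisfying (3.5).

Let $\mathcal F$ be a forest with offsets of this law and independent slices, and let $\gamma$ be the geodesic from its origin. Then $\gamma(k)$ is the origin of $\tau^k\mathcal F$. By (3.4), the variables $X_k=d_{\mathcal F}(\gamma(0),\gamma(k))\le Lk$ are subadditive. By Kingman's theorem, $X_k/k$ converges a.s. Let $c_L$ be the essential infimum of the limit.

Let $X_N^{N'}$ be the same distance with $k=N$, computed using only the slices $-N'<i\le N'$ explored down to level $N'$, and truncated at $LN$. It decreases to $X_N$ as $N'\to\infty$. So, given $\epsilon$, we can choose $N,N'$ such that the event
$$E=\Big\{\lim_{j\to\infty}\frac1j\sum_{i<j}X_N^{N'}\circ\tau^{iN}<(c_L+\epsilon)N\Big\}$$
has positive probability. As an invariant event of a stationary Markov chain, $E$ is a.s. determined by the initial offsets.

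*Step 2: independent blocks.* Let $\Lambda_t$ be the law of the level-$t$ block of a slice started at height 0, conditioned to be nonempty. With positive probability the first face of a slice has degree 4, one child is a leaf, and the other child is displaced by $+1$. The same holds with $-1$. Hence, for fixed $\alpha$ and all $t>\alpha$,
$$C_\alpha^{-1}\Lambda_t\le\Lambda_{t-\alpha}\le C_\alpha\Lambda_t. \tag{3.6}$$

Let $\mathcal B_t$ be a two-sided concatenation of independent blocks of law $\Lambda_t$. Let $\mathcal B_t^J$ consist of the $J$ blocks on each side of its origin.

By Lemma 2.3(a), if $A$ is large then with probability close to 1 at least $J$ slices of $\mathcal F$ on each side, with $|i|\le At^2$, reach level $t$. Also $p(t-\alpha)\le C(1+\alpha)^2t^{-2}$. So by (3.5), the expected number of such slices with offset greater than $m$ is at most $CAe^{-cm}$. Given the offsets and the set of slices reaching level $t$, the blocks are independent with laws $\Lambda_{t-\alpha_i}$.

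By (3.6), it follows that on $E$ the law of the $2J$ central blocks of $\tau^t\mathcal F$ dominates a constant multiple of the law of $\mathcal B_t^J$, uniformly in large $t$. We deduce that for fixed $J$, as $t\to\infty$ with $k/t$ tending to a positive constant, the following hold w.h.p. Here $\gamma$ is the geodesic from the origin of $\mathcal B_t$.

**(A)** $d_{\mathcal B^J_t}(\gamma(0),\gamma(k))\ge(c_L-\epsilon)k$.

**(B)** If at least $N'$ of the $J$ blocks on each side reach level $k$, then $d_{\mathcal B^J_t}(\gamma(0),\gamma(k))\le(c_L+\epsilon)k$. This remains true if we explore only down to level $2k$.

For (A), use the convergence of $X_k/k$ and (3.4). For (B), concatenate the paths realizing $X_N^{N'}\circ\tau^{iN}$ for $t\le iN\le t+k-N$, and complete them along $\gamma$. Under the stated condition, these paths use only the $2J$ central blocks.

By (3.6), (A) and (B) also hold for independent blocks of laws $\Lambda_{t-\alpha_i}$ with bounded $\alpha_i$. The same will be true of the next statement.

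*Step 3: from a point to a level.* In the same regime, we claim that w.h.p.

**(C)** Each vertex $v$ of the level-$k$ base of $\mathcal B^J_t$ satisfies $d_{\mathcal B^J_t}(\gamma(0),v)\ge(c_L-\epsilon)k$.

Take $k'=\lfloor\beta t\rfloor$, with $\beta$ so large that no block of $\mathcal B_t^J$ reaches level $k'-1$, except with small probability. Then the geodesics from all these vertices $v$ pass through $\gamma(k')$.

Let $\epsilon'$ be small and $t'=\lfloor\epsilon't\rfloor$. Divide the level-$(k+t')$ forest of $\mathcal B_t$ into *small blocks* according to their ancestors at level $k$. By Lemma 2.3(a) and (b), the number of small blocks descending from any fixed number of original blocks is tight, and so are the offsets of their ancestors.

After $t'$ steps, the geodesic from $v$ is at the start of a small block descending from $\mathcal B_t^J$, or of the next one. We can therefore apply (B), with $\epsilon'$ in place of $\epsilon$, at all these points at once. For $J'$ large, with probability close to 1, this gives
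$$d_{\mathcal B_t^{J'}}(v,\gamma(k'))\le Lt'+(c_L+\epsilon')(k'-k)\qquad\text{for all }v.$$
By (A), $d_{\mathcal B_t^{J'}}(\gamma(0),\gamma(k'))\ge(c_L-\epsilon')k'$. For $\epsilon'$ small, the triangle inequality and (3.4) give (C).

*Step 4: passing to the sphere.* Let $\mathsf d=\operatorname{dist}^M(\mathbb v,v_*)$, so that $\mathsf d/r$ is tight. By Proposition 2.5(ii), the ball of radius $\epsilon r/4$ around $v_*$ contains a proportion of the vertices which is bounded below in probability. If $\mathsf d\ge k+\epsilon r/2$, the faces meeting this ball are w.h.p. unexplored at level $k$. So by Proposition 2.5(iii), for each $\delta_0>0$ there is $C$ such that, for large $n$,
$$\mathbf P_n[A,\ \mathsf d\ge k+\epsilon r/2]\le Cr^2\,\mathbf P[A]+\delta_0 \tag{3.7}$$
whenever $A$ is determined by the exploration down to level $k$.

Let $k\in[\epsilon r,r/\epsilon]$, and let $t$ be a small multiple of $r$. Divide the level-$k$ forest into blocks according to their ancestors at level $k-t$. In $M$ these blocks are arranged in a cycle.

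Under $\mathbf P$, the slice reaches level $k-t$ with probability at most $C_\epsilon r^{-2}$. Given this, the number of blocks and the offsets $\alpha_i$ of their ancestors are tight, by Lemma 2.3(a) and (b). Given these too, the blocks are independent with laws $\Lambda_{t-\alpha_i}$. By (3.7), we may thus use (B) and (C) for these blocks under $\mathbf P_n$, on the event $\{\mathsf d\ge k+\epsilon r\}$. In (C) we use only paths which stay above the target level.

*Step 5: upper bound.* Take $t=\lfloor\delta r\rfloor$, and let $\gamma$ be the geodesic from $\mathbb v$. Then $\gamma(k)$ is the start of the first block. Each block reaches level $k+t$ with conditional probability at least $c$. It reaches level $k+\epsilon r/2$ with conditional probability at most $C(\delta/\epsilon)^2$.

Choose $J$ large and then $\delta$ small. Outside an event of small $r^2\mathbf P$-measure, either the slice fails to reach level $k+\epsilon r/2$, or there are at least $2J$ blocks and the condition in (B) holds around $\gamma(k)$ for the next $t$ levels. Therefore
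$$\limsup_n\mathbf P_n\big[\mathsf d\ge k+\epsilon r,\ d_M(\gamma(k),\gamma(k+t))>(c_L+\epsilon)t\big]$$
tends to 0 with $\delta$, uniformly in $k$. Each of these distances is at most $Lt$. Summing over the multiples $k$ of $t$ and letting $\epsilon\to0$ gives $d_M(\mathbb v,v_*)\le c_L\mathsf d+o(r)$ in probability.

*Step 6: lower bound.* Take $h=\lfloor\delta r\rfloor$ and $t=\lfloor\delta'h\rfloor$. We first choose $\delta$ small, and then $\delta'$. Let $k$ be a multiple of $h$ in $[\epsilon r,\mathsf d-\epsilon r]$. Let $K$ be the *strip* obtained by exploring the level-$k$ forest for $h$ more levels. We claim that, with probability close to 1, for all such $k$,
$$\text{each path in $\mathcal G(K)$ between the two bases of $K$ has length at least }(c_L-4L\epsilon)h. \tag{3.8}$$

Call a slice of the level-$k$ forest a *barrier* if it reaches $h'=\lfloor\epsilon h\rfloor$ further levels. By Lemma 2.3(b) we may ignore offsets greater than $h'/2$, so each slice is a barrier with probability at most $Ch'^{-2}$. By Lemma 2.3(c) with $m=th'$, the $r^2\mathbf P$-measure of the event that some block contains two barriers is at most
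$$Cr^2\big(h'^{-2}\,t/\sqrt m+h'^{-4}m\big)\le C(r/h')^2\sqrt{t/h'} .$$
This tends to 0 with $\delta'$. Zipping a stretch of the final path without barriers joins its endpoints by a path of length at most $2h'+2$. So we may assume that each vertex of the level-$k$ base is within distance $3\epsilon h$, inside its block, of one end of that block.

Now take a path as in (3.8) of length at most $c_Lh$. By (P1) it has $M$-diameter $O(h)$. Suppose that it comes within distance $\log^4n$ of the geodesic from the start of every block. Heights decrease at unit speed along geodesics, so the whole level-$k$ base then has diameter $O(h)$. But this base separates $\mathbb v$ from $v_*$, and both lie at distance at least $\epsilon r/2$ from it. The Brownian sphere has no cut point. So, by Proposition 2.5(ii), the probability that $M$ contains such a separating set tends to 0 with $\delta$.

We may therefore cut along one of these geodesics which the path avoids. By (P2), the path then lies in the forest obtained by listing the blocks in one of their cyclic orders. Join its starting point to an end of its block, at cost at most $3L\epsilon h$, and apply (C). The number of cyclic orders and block ends is tight, so this proves (3.8).

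Finally, take a geodesic of $\mathcal G(M)$ from $\mathbb v$ to $v_*$. For each $k$, consider its segment from its last visit to the $\log^4n$-neighborhood of the level-$k$ base until its next visit to that of the level-$(k+h)$ base. These segments are disjoint. By (P2), each can be extended at cost $o(r)$ to a path as in (3.8). Summing and letting $\epsilon\to0$ gives $d_M(\mathbb v,v_*)\ge c_L\mathsf d-o(r)$ in probability.

*Step 7: all pairs.* Given the decorated map, the marked edge and $v_*$ are independent and uniform. The numbers of vertices and edges are w.h.p. comparable (see Section 4.4). So the law of a uniform vertex is dominated by a constant times that of a random endpoint of a uniform edge.

Thus $d_M-c_L\operatorname{dist}^M=o(r)$ in probability at two independent uniform vertices. By Proposition 2.5(ii), a large fixed number of such vertices is $\epsilon r$-dense with probability close to 1. By (3.4) the estimate extends to all pairs. Finally, (P1) gives $c_L>0$. $\square$

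### 3.4 Fixing the number of faces

By Propositions 2.5 and 3.3, under $\mathbb P_m$ the map $G$, rescaled by a constant times $m^{-1/4}$, converges to the Brownian sphere. It remains to condition on $|G|$ instead of $|H|$.

*Proof of Theorem 1.2.* *Step 1: sizes.* Apply Proposition 2.4 to $a_y$ with $y=z/z_c$. The resulting series is $\int(z/z_c)^{|G|}d\nu$. Since $|H|\le|G|\le2|H|$ and $\nu[|H|=m]\asymp m^{-5/2}$, the exponential rate must be 1. Hence
$$\nu[|G|=n]\sim An^{-5/2}. \tag{3.9}$$

Taking instead $y=e^s$ gives $\mathbb E_m[e^{s(|G|-|H|)}]\le Ce^{m\psi(s)}$, where $\psi$ is analytic near 0 and $\psi(0)=0$. With $s=\pm m^{-1/2}$ and $\chi=1+\psi'(0)$, we get
$$\mathbb P_m\big[\,\big||G|-\chi m\big|>m^{0.6}\big]=o_m^\infty(m). \tag{3.10}$$

A *pocket* is the filling of a hole of a collar from Proposition 3.2(b), provided it does not contain the root. We include in the pocket the two vertices on its boundary and the cuts at all its vertices. Its *size* is its number of squares plus the number of squares inserted at its vertices. Let $f(j)$ be the total weight of pockets of size $j$.

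Closing the boundary of a pocket into a root edge gives a rooted configuration. The endpoints of this edge lie in no support, and their counting marks are computed with degrees increased by 3 and 1. These changes affect only the root cell. Step 3 of Proposition 3.2 still applies, provided $D_0$ was chosen large enough. So Proposition 2.4 gives
$$f(j)\sim A'j^{-5/2},\qquad A'>0. \tag{3.11}$$

*Step 2: a window of sizes.* Let $I=[n-n^{0.62},n)$. By (3.9) and (3.10), conditioning $\nu$ on $|G|\in I$ or on $\chi|H|\in I$ gives laws at total variation distance $o(1)$. Hence $cn^{-1/4}G$ converges to the Brownian sphere under $\nu[\,\cdot\mid|G|\in I]$, for a suitable $c$.

Call a configuration *good* if its largest pocket of size at most $n^{0.8}$ has size in $[n^{0.64},n^{0.75}]$. Under the last law, the configuration is good w.h.p. The upper bound follows from Proposition 2.5(i). For the lower bound, (3.11) shows that under $\mathbf P$ each node carries a collar with a filling of size at least $n^{0.64}$ with probability at least $cn^{-0.96}$. The first $cn$ nodes all fail with probability $o_n^\infty(n)$. The uniform root is unlikely to lie in the first such filling.

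*Step 3: adjusting one pocket.* Take a good configuration with $|G|=n-i$, where $1\le i\le n^{0.62}$. Choose a largest pocket of size at most $n^{0.8}$, and let $j$ be its size. Replace it by a random pocket of size $j+i$, sampled according to its weight.

Pockets are nested or disjoint. So the new pocket is the unique largest one of size at most $n^{0.8}$, and it can be identified from the result. By (3.11), $f(j)/f(j+i)=1+o(1)$. Thus the image of $\nu$, restricted to good configurations with $|G|=n-i$, is at most $1+o(1)$ times the restriction of $\nu$ to $\{|G|=n\}$.

Average over $i$ and compare total masses using (3.9). This shows that the operation turns $\nu[\,\cdot\mid|G|\in I]$ into a law at total variation distance $o(1)$ from $\nu[\,\cdot\mid|G|=n]$.

The central vertex of the collar separates the pocket from the rest of the graph, so distances outside the pocket do not change. By Proposition 2.5(iv), the old and new pockets have $G$-diameter $O(n^{0.22}\log n)$ w.h.p. So the convergence also holds under $\nu[\,\cdot\mid|G|=n]$.

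By Proposition 3.2(a), reweighting this law by $1/|H|$ makes the unrooted map $G$ distributed as $Q_n$. We have $|H|\in[n/2,n]$, and $|H|=(1+o(1))n/\chi$ w.h.p. by (3.9) and (3.10). So the reweighting changes the law by $o(1)$. $\square$

## 4 Some technical estimates

### 4.1 Proof of Lemma 2.2

Given $(M,T)$, choose a tree in the vertex–face incidence graph whose vertices are those of $T$, the root face, and at most $t-1$ other faces. Its edges are at most $2t$ corners. Split each vertex of $T$ at these corners. This merges the chosen faces, of degrees $2k_i$, into one face of degree $2\ell=\sum2k_i$ and leaves the other faces unchanged.

We recover $(M,T)$ from the new map by specifying at most $2t$ corners of the merged face and a noncrossing partition of them. For $\theta\le1$ the number of choices is at most
$$\sum_{i\le2t}\binom{2\ell}{i}4^i\le(4/\theta)^{2t}e^{2\theta\ell}.$$

The new maps have total weight at most $W_\ell\le(4R)^\ell$. Explore one of them by edge peeling from the merged face, as in [Cur23]. When a side of a hole of perimeter $2\ell'$ is peeled, it reveals a face of degree $2k$ with probability
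$$q_kW_{\ell'+k-1}/W_{\ell'}\le q_k(4R)^{k-1}.$$
It is glued to a given neighboring side with probability $W_{\ell'-1}/W_{\ell'}\ge1/(4R)$.

So, by always peeling next to a given vertex, we make it interior after at most a geometric number of steps. For small $\theta$, the weight $V$ revealed in doing this satisfies $\mathbb E[e^{\theta V}\mid\text{past}]\le e^{C\theta}$.

Perform $j+1$ rounds, in each of which all vertices present at the start of the round are made interior. This reveals every face incident to $T^{+j}$. The first round treats $2\ell$ vertices. Each later round treats at most four times the weight revealed in the previous one. So, for $\theta$ small, the total revealed weight has exponential moment at most $e^{C_j\theta\ell}$. The sum in the lemma is therefore at most
$$(4/\theta)^{2t}\sum_{i\le t}\Big(\sum_kq_k(4R)^ke^{(C_j+2)\theta k}\,\mathbb E_k[e^{\theta s}]\Big)^i\le C^t.\qquad\square$$

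### 4.2 Proof of Lemma 2.3

A node has one child on average. So the expected number of nodes with a given ancestral sequence of heights is the probability of that sequence for a random walk, whose kernel we call $P$. The steps have exponential tails and are nondegenerate. They are symmetric, as one sees by rotating the replacing path through $180^\circ$.

Kill this walk on entering $(-\infty,0]$. It is standard that it is a.s. killed, that it survives $m$ steps from $t$ with probability at most $Ct/\sqrt m$, and that it visits $h$ at most $Ch$ times on average from any starting point. This gives (b).

For (c), let $Y'$ count the exits of generation at most $m$. The bound on $\mathbb EY''$ is the survival estimate. Summing over the last common ancestor of two exits gives $\mathbb E[Y'^2]\le1+Cm$. Taking $m=C't^2$ and applying the Cauchy–Schwarz inequality gives $p(t)\ge ct^{-2}$.

For the upper bound in (a), note that with probability $c_0=q_2R$ a node has exactly two children, both of its own height. Using the union bound in the other cases gives $p\le Pp-c_0p^2$ on the positive integers.

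Let $g(x)=\min(1,A/x^2)$ for $x>0$ and $g(x)=1$ otherwise. If $A$ is large, Taylor expansion gives $Pg-g\le c_0g^2$ for $x>\sqrt A$. Since $p(x)\to0$, if $p-g$ were somewhere positive it would have a positive maximum at some $x>\sqrt A$. At that point
$$0\ge P(p-g)-(p-g)\ge c_0(p^2-g^2)>0,$$
a contradiction.

For (d), explore depth first in the chosen direction until the $j$th exit is reached. Consider the nodes of height $h\ge1$ with no strict ancestor of that height. Their subtrees are explored one after another, and each contains an exit with probability $p(h)$. So on average at most $j/p(h)$ of them are started. Each contains on average at most $Ch$ expanded nodes of height $h$.

By Wald's identity, at most $Cjh^3$ nodes of height $h$ are expanded on average. The children of each contribute at most $Ce^{-ch}$ in expectation to $\sum e^{c\alpha_i}$, if $c$ is small. Summing over $h$ proves (d). $\square$

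### 4.3 Proof of Proposition 2.4

Put $\delta=\min(\kappa/6,1/20)$, and use the norms
$$\|q\|=\sum_k|q_k|W_k^0e^{2\delta k},\qquad\|W\|=\sup_{\ell\ge1}\frac{|W_\ell|}{W^0_\ell e^{2\delta\ell}} .$$
Let $\mathcal W(q,R)$ be the right side of (2.1), with $q$ and $R$ regarded as independent variables. Both $\mathcal W(q,R)$ and $\phi_q(R)$ are affine in $q$ and analytic for $|R|<2e^\delta$.

The half-perimeters of a cell sum to at most $2|\mathfrak c|$. So by (2.2), $\Theta$ is analytic with norm at most $\eta_0$ on $\{|z|<e^\delta/12,\ \|W\|<1\}$. This remains true with an extra factor $e^{\delta|\mathfrak c|}$. Likewise $Z=zW_2+\Theta'(z,W)$ with $|\Theta'|\le\eta_0$. On smaller domains the derivatives of $\Theta$ and $\Theta'$ are $O(\eta_0)$.

When there are no nontrivial cells, $R=R_0(z)=2/(1+\sqrt{1-12z})$, and $\|W\|\le e^{-2\delta}$ for $|z|\le1/12$. On a fixed neighborhood of the compact set $\{(z,R_0(z)):|z|\le1/12\}$, the contraction principle solves
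$$q=z\delta_2+\Theta(z,\mathcal W(q,R))$$
by an analytic function $q(z,R)=z\delta_2+O(\eta_0)$. The remaining equation is
$$F(z,R):=\phi_{q(z,R)}(R)=1,\qquad\text{where}\quad F=R-3zR^2+O(\eta_0).$$
Since $\partial_R\mathcal W_\ell=\binom{2\ell}{\ell}R^\ell\phi_q'(R)$, we have
$$\partial_Rq=O(\eta_0)\,\phi_q'(R),\qquad\partial_RF=(1+O(\eta_0))\,\phi'_q(R). \tag{4.1}$$

Solving $F=1$ gives $z(R)=(R-1)/(3R^2)+O(\eta_0)$. The unperturbed function is injective on the range of $R_0$, and its only critical point is a simple one at $R=2$. So $z(R)$ has one critical point $R_c$ near 2, which is simple and analytic in the parameter. Put $z_c=z(R_c)$.

The inverse $R(z)$ is analytic in a fixed disk of radius greater than $1/12$, slit along $z_c[1,\infty)$. Near $z_c$ it is analytic in $\sqrt{1-z/z_c}$. The equations determine the Taylor coefficients at $z=0$ recursively, so this solution is the combinatorial one.

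By (4.1), $\phi'_q(R_c)=0$. Hence $q$, $W$ and $Z$, viewed as analytic functions of $R$ along the curve $F=1$, have zero derivative at $R_c$. Their expansions in $\sqrt{1-z/z_c}$ therefore have no linear term. The cubic coefficient of $Z$ is within $O(\eta_0)$ of its unperturbed value, which is nonzero by Tutte's formula.

The transfer theorem [FS09, Chapter VI] gives the asymptotics of $Z$. It also gives
$$|z_c^n\,[z^n]R|\asymp n^{-3/2},\qquad|z_c|^n\big(\|[z^n]q\|+\|[z^n]W\|\big)\le C(1+n)^{-5/2}. \tag{4.2}$$

If $a\ge0$ does not depend on $z$, then $z_c>0$ by Pringsheim's theorem. We have shown that $q(z_c)$ is critical. Regularity and the exponential moment of $s$ follow from $\|q\|<\infty$ and the spare factor $e^{\delta|\mathfrak c|}$. $\square$

### 4.4 Proof of Proposition 2.5

*Part (iii).* The size of a decorated slice has characteristic function $\varphi(x)=R(z_ce^{ix})/R_c$. The square-root singularity and aperiodicity give $|\varphi(x)|\le1-c|x|^{1/2}$ and $|\varphi'(x)|\le C|x|^{-1/2}$ on $[-\pi,\pi]$. Integrating by parts in the inversion formula, $j$ independent slices have total size $m$ with probability at most
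$$m^{-1}\int_{-\pi}^\pi j\,|\varphi'|\,|\varphi|^{j-1}\,dx\le C/m .$$
Apply this to the unexplored slices and divide by $\mathbf P[|H|=n]\asymp n^{-3/2}$.

*Part (iv).* The size of the root cell has an exponential tail under $\nu$. Rerooting gives the bound for all cells.

Differentiating (2.1) under the constraint $\phi_q(R)=1$ gives
$$\frac{\partial W_\ell}{\partial q_k}=\frac{\ell}{k+\ell}\binom{2\ell}{\ell}\binom{2k-1}{k}R^{k+\ell}.$$
This is a bounded operator for our norms, while $\partial_W\Theta=O(\eta_0)$. So configurations whose tree has a chain of $j$ cells starting from the root cell have weight $O((C\eta_0)^{j-2})$. Outside a set of measure $o_n^\infty(n)$, the tree thus has diameter at most $\log^2n$.

The $\nu$-measure of configurations with $|H|\le n$ containing a gasket with a given property is at most $Cn$ times the $\mathbf P$-probability of that property. Except with $\mathbf P$-probability $o_n^\infty(n)$, the following hold.

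- A slice with at most $3n^{0.8}$ nodes has at most $n^{0.41}$ generations. This follows from [ADJ13], which bounds the probability of $h$ generations given $N$ nodes by $Ce^{-ch^2/N}$. Its heights are then at most $n^{0.21}$ in absolute value, by the random walk description in Section 4.2.
- A slice with $N\in[\sqrt n,3n]$ nodes has $(1+o(1))N/R$ leaves. The half-degrees $k$ of its faces are at most $\log^2n$ and satisfy $\sum k(k-1)=(c+o(1))N$.

The first statement bounds the diameters of the gaskets in a part with at most $n^{0.8}$ squares. With the bounds on the cells and on the tree, this proves (iv).

*Parts (i) and (ii).* Unrooted configurations of size $n$ have total weight of order $n^{-7/2}$. Those with a marked neck whose decoration has size $i$ have weight
$$z_c^n\sum_k(2k)^{-1}\,[z^i]q_k\,[z^{n-i}]W_k .$$
By (4.2), under $\mathbb P_n$ the expected number of necks whose smaller part has size $i\ge1$ is at most $Cni^{-5/2}$. So w.h.p. all smaller parts have size at most $n^{0.7}$. Also, the smaller parts of size greater than $m$ have expected total size at most $Cnm^{-1/2}$.

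Orient each neck toward its larger part. The tree has a sink. Since cells have at most $\log^2n$ squares, w.h.p. the sink is a gasket $M_*$, all of whose decorations have size at most $n^{0.7}$. With probability $1-O(m^{-1/2})-o(1)$, it has at least $n/(2m)$ faces. By the second statement above, it then has a comparable number of vertices.

The law of the configuration under $\mathbf P_n$ is $\mathbb P_n$ biased by $B=\sum\#\mathcal E\cdot\#\mathcal V$, where the sum is over gaskets. We have $B\le Cn^2$, and $\mathbb E_nB\asymp n^2$ by (4.2). So the density is bounded. Gaskets other than $M_*$ contribute $O(n^{1.7})$ to $B$, so $M=M_*$ w.h.p. under $\mathbf P_n$. We have also shown that $B/n^2$ is bounded away from 0 in $\mathbb P_n$-probability.

It remains to prove that $\#\mathcal E(M)/n$ converges in $\mathbf P_n$-probability. Let $1/\beta$ be the mean size of the decoration of a node, counting 0 for a leaf. It is finite by (4.2). Explore depth first until $(1-\delta)n$ squares have been found. Let $A$ be the event that this happens and that the half-degrees of the explored faces do not sum to within $\delta n$ of $\beta(1-\delta)n$.

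Exploring $\lfloor\sqrt n\rfloor$ independent slices in turn reads an initial segment of an i.i.d. sequence, whose length divided by $n$ is tight. By the law of large numbers, w.h.p. none of these slices satisfies $A$. So $\mathbf P[A]=o(n^{-1/2})$.

Under $\mathbf P_n$, w.h.p. at least $\delta n/2$ squares remain unexplored, since the decorations are small. So (iii) gives $\mathbf P_n[A]\to0$. The unexplored faces have total half-degree at most $2\delta n$. Hence $\#\mathcal E(M)/n\to\beta$.

It follows that $B/n^2$ converges to a positive constant under $\mathbf P_n$, and therefore also under $\mathbb P_n$. So the density tends to 1, which proves (i). Given its face degrees, $M$ is uniform. So Theorem 2.1 and the second statement above prove (ii). $\square$

## References

[AA17] L. Addario-Berry and M. Albenque. The scaling limit of random simple triangulations and random simple quadrangulations. *Ann. Probab.* 45 (2017).

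[AA21] L. Addario-Berry and M. Albenque. Convergence of non-bipartite maps via symmetrization of labeled trees. *Ann. H. Lebesgue* 4 (2021).

[ADJ13] L. Addario-Berry, L. Devroye and S. Janson. Sub-Gaussian tail bounds for the width and height of conditioned Galton–Watson trees. *Ann. Probab.* 41 (2013).

[BBG12] G. Borot, J. Bouttier and E. Guitter. A recursive approach to the $O(n)$ model on random maps via nested loops. *J. Phys. A* 45 (2012).

[BDG04] J. Bouttier, P. Di Francesco and E. Guitter. Planar maps as labeled mobiles. *Electron. J. Combin.* 11 (2004).

[BFSS01] C. Banderier, P. Flajolet, G. Schaeffer and M. Soria. Random maps, coalescing saddles, singularity analysis, and Airy phenomena. *Random Structures Algorithms* 19 (2001).

[BG12] J. Bouttier and E. Guitter. Planar maps and continued fractions. *Comm. Math. Phys.* 309 (2012).

[Bor14] G. Borot. Formal multidimensional integrals, stuffed maps, and topological recursion. *Ann. Inst. Henri Poincaré D* 1 (2014).

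[CL19] N. Curien and J.-F. Le Gall. First-passage percolation and local modifications of distances in random triangulations. *Ann. Sci. Éc. Norm. Supér.* 52 (2019).

[Cur23] N. Curien. *Peeling Random Planar Maps.* Lecture Notes in Mathematics 2335, Springer, 2023.

[DI93] P. Di Francesco and C. Itzykson. A generating function for fatgraphs. *Ann. Inst. H. Poincaré Phys. Théor.* 59 (1993).

[ES88] R. Edwards and A. Sokal. Generalization of the Fortuin–Kasteleyn–Swendsen–Wang representation and Monte Carlo algorithm. *Phys. Rev. D* 38 (1988).

[FS09] P. Flajolet and R. Sedgewick. *Analytic Combinatorics.* Cambridge University Press, 2009.

[GH20] E. Gwynne and T. Hutchcroft. Anomalous diffusion of random walk on random planar maps. *Probab. Theory Related Fields* 178 (2020).

[GM21] E. Gwynne and J. Miller. Random walk on random planar maps: spectral dimension, resistance and displacement. *Ann. Probab.* 49 (2021).

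[Hol26] N. Holden. The Tutte embedding of tree-weighted planar maps converges to Liouville quantum gravity. arXiv:2610.10501.

[KSW96] V. Kazakov, M. Staudacher and T. Wynter. Exact solution of discrete two-dimensional $R^2$ gravity. *Nuclear Phys. B* 471 (1996).

[Leh19] T. Lehéricy. First-passage percolation in random planar maps and Tutte's bijection. arXiv:1906.10079.

[LG13] J.-F. Le Gall. Uniqueness and universality of the Brownian map. *Ann. Probab.* 41 (2013).

[LP08] J.-F. Le Gall and F. Paulin. Scaling limits of bipartite planar maps are homeomorphic to the 2-sphere. *Geom. Funct. Anal.* 18 (2008).

[Mar22] C. Marzouk. On scaling limits of random trees and maps with a prescribed degree sequence. *Ann. H. Lebesgue* 5 (2022). Numbering as in arXiv:1903.06138.

[Mie13] G. Miermont. The Brownian map is the scaling limit of uniform random plane quadrangulations. *Acta Math.* 210 (2013).

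[OAI26] OpenAI. Random walks on critical FK–Ising maps and Liouville Brownian motion; A linear clock for random walk on tree-weighted planar maps. Preprints, github.com/openai/math, 2026.

[Pag25] N. Pagliaroli. Enumerating planar stuffed maps as hypertrees of mobiles. arXiv:2506.06086.

[ST07] D. Spielman and S.-H. Teng. Spectral partitioning works: planar graphs and finite element meshes. *Linear Algebra Appl.* 421 (2007).

[Stu26] B. Stufler. Non-bijective scaling limits and phase transitions of planar maps. arXiv:2608.21063.
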